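\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Dbar}{\overline{\mathbb{D}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\gv}{{\tt g}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
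\newcommand{\cV}{\mathcal{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\df}[1]{{\bf #1}}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\real}{Re}

\title[Pseudoconvex free domains]{Bounded analytic functions on\\ pseudoconvex free domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A free domain is called pseudoconvex if each of its matrix levels is pseudoconvex in the classical sense. We prove that every such domain, however irregular its boundary, is cut out of its similarity envelope by one inequality $\|\delta(X)\|<1$, where $\delta$ is an operator-valued free analytic function. The proof rests on a Nevanlinna--Pick theorem valid on all pseudoconvex free domains. That theorem also yields norm preserving extension from subvarieties and a corona theorem with the optimal bound. For domains with a regular, uniformly continuous defining function, pseudoconvexity is shown to be equivalent to the existence of a proper free analytic map into a convex set. Finally, free polynomial hulls are identified with plurisubharmonic hulls.
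\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this article is the class of free noncommutative (nc) domains that are pseudoconvex at every matrix size. We show that they are analytic preimages of a ball (Theorem \ref{t:main}). We also show that the interpolation, extension and corona theorems for bounded analytic functions hold on all of them, with the best possible constants (Theorems \ref{t:pick} and \ref{t:ext}). The starting point is the theorem of Dym, Helton, Klep, McCullough and Vol\v{c}i\v{c} \cite{DHKMV} that a plurisubharmonic nc rational function is a convex function of an analytic mapping. Theorem \ref{t:main} is the corresponding statement for domains. It assumes no defining function, rational or otherwise.

\subsection{Basic notation and terminology}
Fix a positive integer $\gv$, and write $M(\C)^\gv$ for the sequence $(M_n(\C)^\gv)_n$. For a tuple $X=(X_1,\dots,X_\gv)$, let $H_X$ be the Hilbert space on which it acts and put $\|X\|=\max_j\|X_j\|$. Sums, direct sums and products with a single matrix are formed coordinatewise, and $X^{(m)}$ is the direct sum of $m$ copies of $X$. An \df{intertwiner} $T:X\to Y$ is a linear map $T:H_X\to H_Y$ such that $TX_j=Y_jT$ for all $j$.

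A subset $\Omega=(\Omega(n))_n$ of $M(\C)^\gv$ is a \df{free set} if it is closed under unitary conjugation and
\[
 X\oplus Y\in\Omega\quad\Longleftrightarrow\quad X\in\Omega\ \text{ and }\ Y\in\Omega .
\]
It is a \df{free domain} if, in addition, it contains $0$ and each \df{level} $\Omega(n)$ is open. Neither boundedness nor connectedness is required. A free domain is \df{pseudoconvex} if each level is a pseudoconvex open subset of $\C^{\gv n^2}$; that is, each level has a continuous plurisubharmonic exhaustion function. These functions need not be related to one another. The \df{similarity envelope} of $\Omega$ is
\[
 \tOm=\{SXS^{-1}: X\in\Omega,\ S\text{ invertible}\}.
\]

\begin{example}\label{ex:basic}
Free domains with convex levels are pseudoconvex. So are the \df{polynomial polyhedra} $\{X:\|p(X)\|<1\}$, where $p$ is a matrix of nc polynomials in $x_1,\dots,x_\gv$ with $\|p(0)\|<1$. So are the sets $\{X:r(X,X^*)\prec0\}$, where $r$ is a symmetric polynomial with positive semidefinite complex Hessian and $r(0)<0$. Increasing unions of pseudoconvex free domains are pseudoconvex. The spectral radius is continuous and plurisubharmonic on $M_n(\C)$, and hence
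\[
 \Omega_0=\{X\in M(\C): \|X\|<1,\ \spr(X)<\tfrac12\}
\]
is pseudoconvex too. Its similarity envelope is $\{X:\spr(X)<\frac12\}$. \qed
\end{example}

\subsection{Free functions}
Let $\cE$ and $\cF$ be Hilbert spaces. We abbreviate $I_\cE\otimes T$ and $I_\cF\otimes T$ to $T$. A $B(\cE,\cF)$-valued \df{free function} on a free domain $\Omega$ assigns to each $X\in\Omega$ a bounded operator $F(X):\cE\otimes H_X\to\cF\otimes H_X$, in such a way that
\[
 TF(X)=F(Y)T\qquad\text{for every intertwiner } T:X\to Y.
\]
It is \df{contractive} if $\|F(X)\|\le1$ for all $X\in\Omega$. A free function respects direct sums. The rule $F(SXS^{-1})=SF(X)S^{-1}$ extends it uniquely to a free function on $\tOm$, and this extension is used without comment. A free function that is locally bounded on each level is analytic on each level \cite[Chapter 7]{KVV14}. In particular, a contractive free function on $\Omega$ is analytic on $\tOm$.

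\subsection{Main results}
The first result describes all pseudoconvex free domains in terms of the similarity invariant ones.

\begin{theorem}\label{t:main}
A free domain $\Omega$ is pseudoconvex if and only if the levels of $\tOm$ are pseudoconvex and there is an operator-valued free analytic function $\delta$ such that
\begin{equation}\label{e:main}
 \Omega=\{X\in\tOm:\|\delta(X)\|<1\}.
\end{equation}
\end{theorem}

The function $\delta$ is produced by interpolation. If $F$ is contractive and $F(X)\alpha=\beta$, then $F(SXS^{-1})S\alpha=S\beta$. This gives an evident necessary condition on the data $(X,\alpha,\beta)$, and on a pseudoconvex domain there is no other.

\begin{theorem}\label{t:pick}
Suppose $\Omega$ is a pseudoconvex free domain, $X\in\tOm$, $\alpha\in\cE\otimes H_X$ and $\beta\in\cF\otimes H_X$. There is a contractive $B(\cE,\cF)$-valued free analytic function $F$ on $\Omega$ with $F(X)\alpha=\beta$ if and only if
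\begin{equation}\label{e:pick}
 \|S\beta\|\le\|S\alpha\|\qquad\text{whenever } SXS^{-1}\in\Omega.
\end{equation}
\end{theorem}

Call $\cV\subseteq\Omega$ \df{saturated} if it is closed under direct sums and contains every point of $\Omega$ that is similar to a point of $\cV$. The common zero set of any family of free functions is saturated. A function $G$ on $\cV$ \df{respects direct sums and similarities} if $G(X\oplus Y)=G(X)\oplus G(Y)$ and $G(SXS^{-1})=SG(X)S^{-1}$ whenever the arguments lie in $\cV$.

\begin{theorem}\label{t:ext}
Suppose $\Omega$ is a pseudoconvex free domain.
\begin{enumerate}[\rm(a)]
\item Let $\cV\subseteq\Omega$ be saturated. Every bounded operator-valued function on $\cV$ that respects direct sums and similarities extends to a free analytic function on $\Omega$ with the same supremum norm.
\item If $a$ and $b$ are operator-valued free functions with $b(X)^*b(X)\preceq a(X)^*a(X)$ for all $X\in\Omega$, then $b=ca$ for some contractive free analytic function $c$.
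\end{enumerate}
In particular, if $\sum_i a_i^*a_i\succeq\ve^2$ on $\Omega$, then $\sum_i c_ia_i=1$ for a row $c=(c_i)$ of free analytic functions of norm at most $1/\ve$.
\end{theorem}

The remaining two results concern defining functions that are continuous uniformly in the matrix size. Under this assumption the similarity envelope disappears from the statements. A \df{gauge} is a function $\rho:M(\C)^\gv\to\mathbb R$ such that
\begin{enumerate}[(G1)]
\item $\rho$ is invariant under unitary conjugation;
\item $\rho(X\oplus Y)=\max\{\rho(X),\rho(Y)\}$; and
\item on each ball $\{\|X\|\le R\}$, the function $\rho$ has a modulus of continuity $\omega_R$ that does not depend on the level.
\end{enumerate}
For instance, the largest eigenvalue of $\varphi(X,X^*)$ is a gauge if $\varphi$ is a symmetric matrix polynomial, or a limit of such polynomials uniformly on balls. A free domain $\Omega$ is \df{regular} if there is a gauge $\rho$ such that $\Omega=\{\rho<0\}$ and, at each level, $\Omega$ is the interior of $\{\rho\le0\}$. The gauge is not required to be plurisubharmonic.

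\begin{theorem}\label{t:proper}
A regular free domain $\Omega$ is pseudoconvex if and only if there is a proper operator-valued free analytic map $q=(\delta,F)$ from $\Omega$ into the convex set $\{(D,T):\|D\|<1\}$. Here proper means that the sets
\[
 \{X\in\Omega(n):\|\delta(X)\|\le r,\ \|F(X)\|\le R\},\qquad r<1,\ R<\infty,
\]
are compact.
\end{theorem}

\begin{theorem}\label{t:oka}
Suppose $K\subseteq M(\C)^\gv$ is nonempty and $\sup_{Z\in K}\|Z\|<\infty$. For $X\in M(\C)^\gv$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\|p(X)\|\le\sup_{Z\in K}\|p(Z)\|$ for every matrix $p$ of nc polynomials in $x_1,\dots,x_\gv$.
\item $\rho(X)\le\sup_{Z\in K}\rho(Z)$ for every gauge $\rho$ that is plurisubharmonic on each level.
\end{enumerate}
Consequently, a bounded sublevel set $\{\rho\le0\}$ of a plurisubharmonic gauge is an intersection of sets $\{X:\|p(X)\|\le1\}$.
\end{theorem}

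\begin{rem}
The domain $\Omega_0$ of Example \ref{ex:basic} marks the limits of these statements. Let $J_N$ denote the nilpotent Jordan block of size $N$. Since $\Omega_0$ contains $tJ_N$ for all $N$ and $0<t<1$, the Taylor series of a bounded free function on $\Omega_0$ is bounded on the unit disc. The function therefore extends to all strict contractions. Thus bounded functions cannot detect the similarity envelope in \eqref{e:main}.

Likewise, $\rho=\max\{\|X\|,2\spr(X)\}$ is continuous and plurisubharmonic on each level and satisfies (G1) and (G2). It is at most $1$ on $K=\{J_N:N\ge1\}$ and equals $2$ at the scalar $1$, which satisfies Theorem \ref{t:oka}(i). So (G3) cannot be weakened to continuity on each level. \qed
\end{rem}

\subsection{Background and motivation}
Convex free sets are well understood. By the Effros--Winkler theorem \cite{EW97}, a closed matrix convex set is an intersection of solution sets of linear matrix inequalities. In the semialgebraic case one inequality suffices \cite{HM12}. It is then natural to ask which free sets can be mapped properly into a convex one by an analytic change of variables. This is the question that motivates \cite{DHKMV}, where it is approached through plurisubharmonic nc functions. Such functions were shown to be convex functions of analytic ones for polynomials in \cite{GHV11,Gre12}, for rational functions in \cite{DHKMV}, and for uniformly real analytic functions by Pascoe \cite{Pas}. Those proofs work with the coefficients of an nc function, and a pseudoconvex domain does not come with such a function. Our method is geometric instead. The price is that the maps in Theorems \ref{t:main} and \ref{t:proper} are operator-valued and are not constructed explicitly. We make no claim about rationality or about finite dimensional targets.

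A second source is the theory of bounded free functions. Agler and McCarthy proved interpolation, extension and corona theorems on polynomial polyhedra \cite{AM15a,AM15b}; see also \cite{Bal15,SSS18}. Ball, Marx and Vinnikov \cite{BMV18} treat domains $\{\|\delta\|<1\}$ for a given operator-valued nc function $\delta$. Thus results like Theorems \ref{t:pick} and \ref{t:ext} are known once a presentation such as \eqref{e:main} is supplied. Indeed, in \cite{AHKM18} a free set is called pseudoconvex when it is a polynomial polyhedron. What is new here is that classical pseudoconvexity of the levels suffices, and that it produces the presentation.

The classical counterparts of Theorem \ref{t:ext} are false. The corona theorem fails on some smoothly bounded pseudoconvex domains \cite{Sib87}. Even in the bidisc, norm preserving extension essentially forces the subvariety to be a retract \cite{AM03}. Theorem \ref{t:oka} does have a classical counterpart, which is usually derived from the solution of the Levi problem. No such result is used below.

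Several ideas are borrowed. The link between closure under restrictions and analytic inequalities is a theme of Agler's model theory \cite{Agl88}. Lemma \ref{l:algebra} is the standard reconstruction argument of Tannaka duality \cite{DM82}. The duality in Lemma \ref{l:finite} follows Cole, Lewis and Wermer \cite{CLW92} and McCullough \cite{McC96}. The discs in Section \ref{sec:oka} are free analogs of those of Poletsky \cite{Pol93}, and their construction from slowly varying operators is in the spirit of \cite{Voi91}.

\subsection{Readers' guide}
Section \ref{sec:prelim} extracts from pseudoconvexity the one algebraic property that is needed for interpolation. Theorems \ref{t:pick} and \ref{t:ext} are proved in Section \ref{sec:pick}. Theorem \ref{t:main} is deduced in Section \ref{sec:main}, along with an analog of Lempert's theorem. Sections \ref{sec:proper} and \ref{sec:oka} contain the proofs of Theorems \ref{t:proper} and \ref{t:oka}.

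\section{Pseudoconvex preliminaries}\label{sec:prelim}

Throughout this section $\Omega$ is a pseudoconvex free domain. By unitary invariance, it makes sense to say that a tuple on any finite dimensional Hilbert space belongs to $\Omega$. By convention the tuple on the zero space does. The compression of $X$ to a subspace $M$ is denoted $X_M$.

A \df{disc} is a continuous map $\psi:\Dbar\to\C^N$ that is analytic on $\mathbb D$. An open set $G\subseteq\C^N$ is pseudoconvex if and only if it satisfies the \df{continuity principle}: whenever discs $\psi_k$ with values in $G$ converge uniformly to a disc $\psi$ with $\psi(\TT)\subseteq G$, it follows that $\psi(\Dbar)\subseteq G$. See \cite[Chapter II]{Ran86}.

\subsection{Kernels and ranges of intertwiners}

\begin{prop}\label{p:kerran}
If $X,Y\in\Omega$ and $T:X\to Y$ is an intertwiner, then the four tuples
\[
 X_{\ker T},\qquad X_{(\ker T)^\perp},\qquad Y_{\rng T},\qquad Y_{(\rng T)^\perp}
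\]
belong to $\Omega$.
\end{prop}

\begin{proof}
Let $Z=X\oplus Y$. For $0\le t<1$, let $M_t\subseteq H_X\oplus H_Y$ be the graph of $\frac{t}{1-t}T$, and let $M_1=\ker T\oplus\rng T$. These subspaces are invariant for $Z$. Choose orthonormal bases $(u_i)$ of $(\ker T)^\perp$ and $(v_i)$ of $\rng T$ with $Tu_i=\sigma_iv_i$ and $\sigma_i>0$. For every $t\in[0,1]$, the space $M_t$ is spanned by $\ker T\oplus0$ and the nonzero, mutually orthogonal vectors $(1-t)u_i\oplus t\sigma_iv_i$. Hence the projection $Q_t$ onto $M_t$ depends continuously on $t\in[0,1]$.

Consider the discs
\[
 \psi_t(z)=Q_tZQ_t+z\,Q_tZQ_t^\perp+Q_t^\perp ZQ_t^\perp .
\]
Since $Q_t^\perp ZQ_t=0$, for $|z|=1$ the tuple $\psi_t(z)$ is the conjugate of $Z$ by the unitary $zQ_t+Q_t^\perp$. Thus $\psi_t(\TT)\subseteq\Omega$ for all $t$. The set of $t$ with $\psi_t(\Dbar)\subseteq\Omega$ is open, and it is closed by the continuity principle. It contains $0$, because $\psi_0$ is constantly equal to $Z$. Therefore $\psi_1(0)\in\Omega$. This tuple is the direct sum of the four tuples in the statement.
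\end{proof}

For $X\in\Omega$, call a subspace $M\subseteq H_X$ \df{admissible} if it is invariant for $X$ and $X_M\in\Omega$.

\begin{cor}\label{c:adm}
Let $X,Y\in\Omega$.
\begin{enumerate}[\rm(a)]
\item If $M$ is admissible for $X$, then $X_{M^\perp}\in\Omega$, and the projection onto $M^\perp$ is an intertwiner $X\to X_{M^\perp}$.
\item Images and preimages of admissible subspaces under an intertwiner $T:X\to Y$ are admissible.
\item Sums and intersections of admissible subspaces are admissible.
\item $\tOm$ is a free domain. It contains every block upper triangular tuple whose diagonal blocks lie in $\tOm$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), apply Proposition \ref{p:kerran} to the inclusion $X_M\to X$. The image of $M$ under $T$ is the range of $T|_M:X_M\to Y$. The preimage of $M'$ is the kernel of the composite $X\to Y\to Y_{M'^\perp}$. This proves (b). For (c), $M+M'$ is the range of the addition map $X_M\oplus X_{M'}\to X$, and $M\cap M'$ is the preimage of $M'$ under $X_M\to X$.

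If $X'\oplus X''$ is similar to $Z\in\Omega$, then $X'$ is similar to the restriction of $Z$ to the range of an idempotent intertwiner $Z\to Z$. Hence $X'\in\tOm$, and it follows that $\tOm$ is a free domain. A block upper triangular tuple is similar to tuples arbitrarily close to its block diagonal part, which gives the last claim.
\end{proof}

\subsection{A cone of inner products}
For $X\in\tOm$, let
\[
 \cC(X)=\{P\succ0: P^{1/2}XP^{-1/2}\in\Omega\}.
\]
It is a nonempty open cone of selfadjoint matrices. By the polar decomposition, $SXS^{-1}\in\Omega$ if and only if $S^*S\in\cC(X)$.

\begin{lemma}\label{l:cone}
Let $X\in\tOm$. If $P\in\cC(X)$ and $T:X\to W$ is an intertwiner with $W\in\Omega$, then $P+T^*T\in\cC(X)$. In particular, $\cC(X)$ is convex.
\end{lemma}

\begin{proof}
Let $X'=P^{1/2}XP^{-1/2}$. The map $L\xi=P^{1/2}\xi\oplus T\xi$ is an injective intertwiner $X\to X'\oplus W$. Its range is also the range of $LP^{-1/2}:X'\to X'\oplus W$, and so is admissible. The restriction of $X'\oplus W$ to this range is unitarily equivalent to $(L^*L)^{1/2}X(L^*L)^{-1/2}$. Thus $P+T^*T=L^*L\in\cC(X)$. Taking $T=P'^{1/2}$ with $P'\in\cC(X)$ shows that the cone $\cC(X)$ is closed under addition.
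\end{proof}

\subsection{An algebra attached to a point}
We have not shown that every invariant subspace is admissible. The next lemma enlarges the algebra generated by a tuple so as to compensate.

\begin{lemma}\label{l:algebra}
Let $Z\in\Omega$ act on $H$. There is a unital algebra $\cA\subseteq B(H)$ containing $Z_1,\dots,Z_\gv$ such that
\begin{enumerate}[\rm(a)]
\item the elements of $\cA$ commute with all intertwiners $Z\to Z$; and
\item for each $m$, every subspace of $H^m$ that is invariant under the diagonal action of $\cA$ is admissible for $Z^{(m)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ consist of those $a\in B(H)$ such that, for all $m$, the operator $a^{(m)}$ leaves invariant every admissible subspace for $Z^{(m)}$. It is a unital algebra containing the $Z_j$. The graph of an intertwiner $Z\to Z$ is admissible for $Z^{(2)}$, which proves (a).

Give $B(H)$ the Hilbert--Schmidt norm and identify it with $H^n$, where $n=\dim H$, so that $a^{(n)}$ becomes left multiplication by $a$. By Corollary \ref{c:adm}(c) there is a smallest admissible subspace $N\subseteq B(H)$ containing $I$. If $a\in\cA$, then $a=aI\in N$. For $\xi\in H^m$, the map $e_\xi(b)=b^{(m)}\xi$ is an intertwiner $Z^{(n)}\to Z^{(m)}$. If $M\subseteq H^m$ is admissible and $\xi\in M$, then $e_\xi^{-1}(M)$ is admissible and contains $I$, so it contains $N$. Hence $N\subseteq\cA$. Thus $\cA=N$ is admissible, and so is each cyclic subspace $e_\xi(\cA)$. An $\cA$-invariant subspace is a finite sum of cyclic ones, which proves (b).
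\end{proof}

\section{Interpolation, extension and division}\label{sec:pick}

This section proves Theorems \ref{t:pick} and \ref{t:ext}. As before, $\Omega$ is a pseudoconvex free domain. The interpolation problem is first solved on a finite subset of $\Omega$, which is represented by the direct sum $Z$ of its points.

\begin{lemma}\label{l:finite}
Let $Z$, $H$ and $\cA$ be as in Lemma \ref{l:algebra}. Let $\alpha=(\alpha_1,\dots,\alpha_r)\in H^r$ and $\beta\in H^s$. Suppose
\begin{equation}\label{e:allT}
 \|T\beta\|\le\|T\alpha\|\qquad\text{for all } W\in\Omega \text{ and all intertwiners } T:Z\to W.
\end{equation}
Then there is an $s\times r$ matrix $b$ over $\cA$ with $\|b\|\le1$ and $b\alpha=\beta$.
\end{lemma}

\begin{proof}
The subspace $N=\sum_i\cA\alpha_i$ is admissible. Apply \eqref{e:allT} to the projection onto $N^\perp$, using Corollary \ref{c:adm}(a). It follows that the components of $\beta$ lie in $N$. Hence $b_0\alpha=\beta$ for some $s\times r$ matrix $b_0$ over $\cA$. Let
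\[
 \cI=\Big\{(a_1,\dots,a_r)\in\cA^r:\sum_i a_i\alpha_i=0\Big\},
\]
and let $\cJ$ be the space of $s\times r$ matrices whose rows lie in $\cI$. It suffices to show that $d=\dist(b_0,\cJ)$ is at most $1$.

Assume $d>0$. Some linear functional of norm one on $B(H^r,H^s)$ vanishes on $\cJ$ and takes the value $d$ at $b_0$. Represent it by a matrix of trace norm one and take a singular value decomposition. This gives an integer $m$ and unit vectors $\xi\in(H^m)^r$ and $\eta\in(H^m)^s$ such that, with $\cA$ acting diagonally on $H^m$,
\[
 \langle b_0\xi,\eta\rangle=d,\qquad \langle b\xi,\eta\rangle=0\quad\text{for } b\in\cJ .
\]
Since $\cI$ is a left $\cA$-module, the subspace $M=\{\sum_ia_i\xi_i:a\in\cI\}$ of $H^m$ is $\cA$-invariant, and hence admissible. Taking for $b$ a matrix with one nonzero row shows that the components of $\eta$ are orthogonal to $M$. Let $Q$ be the projection onto $M^\perp$ and let $W=(Z^{(m)})_{M^\perp}$, a point of $\Omega$. The formula
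\[
 T\Big(\sum_ia_i\alpha_i\Big)=Q\sum_ia_i\xi_i,\qquad a_i\in\cA,
\]
gives a well defined linear map $T:N\to M^\perp$. It is an intertwiner $Z_N\to W$ because $Z_j\in\cA$. It satisfies $T\alpha=Q\xi$ and $T\beta=Qb_0\xi$.

To apply \eqref{e:allT} we extend $T$ to $H$. With respect to $H=N\oplus N^\perp$, write
\[
 Z=\begin{bmatrix}Z_N&E\\0&Z_{N^\perp}\end{bmatrix},\qquad\text{and put}\qquad
 W'=\begin{bmatrix}W&\ve TE\\0&Z_{N^\perp}\end{bmatrix}.
\]
Since $W\oplus Z_{N^\perp}\in\Omega$ and $\Omega$ is open, $W'\in\Omega$ for small $\ve>0$. The map $T\oplus\ve^{-1}I$ is an intertwiner $Z\to W'$, and it agrees with $T$ on the components of $\alpha$ and $\beta$. Therefore
\[
 d=\langle Qb_0\xi,\eta\rangle\le\|T\beta\|\le\|T\alpha\|=\|Q\xi\|\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pick}]
Only sufficiency needs proof. After applying a similarity to the data, we may assume $X\in\Omega$. The vectors $\alpha$ and $\beta$ involve only finite dimensional subspaces of $\cE$ and $\cF$, so we may also assume $\cE=\C^r$ and $\cF=\C^s$.

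Let $T:X\to W$ be an intertwiner with $W\in\Omega$. By Lemma \ref{l:cone}, $\ve I+T^*T\in\cC(X)$ for all $\ve>0$. Apply \eqref{e:pick} to the square root of this matrix and let $\ve\to0$. The result is $\|T\beta\|\le\|T\alpha\|$.

Let $\cS$ be a finite subset of $\Omega$ containing $X$, and let $Z=\bigoplus_{Y\in\cS}Y$. Regard the components of $\alpha$ and $\beta$ as vectors in $H_Z$. An intertwiner defined on $H_Z$ restricts to one on $H_X$, so \eqref{e:allT} holds. Let $b$ be the contraction supplied by Lemma \ref{l:finite}. By Lemma \ref{l:algebra}(a), its entries commute with the projections onto the summands $H_Y$ and with all intertwiners between summands. Hence $b=\bigoplus_{Y\in\cS}F(Y)$, where the $F(Y)$ are contractions and
\begin{equation}\label{e:finiteset}
 F(X)\alpha=\beta,\qquad TF(Y)=F(Y')T\quad\text{for } Y,Y'\in\cS,\ T:Y\to Y'.
\end{equation}

Form the product, over all $Y\in\Omega$, of the closed unit balls of $B(H_Y^r,H_Y^s)$. It is compact. The conditions \eqref{e:finiteset} define a nonempty closed subset, which shrinks as $\cS$ grows. A point common to all these subsets is a contractive free function with $F(X)\alpha=\beta$. Being bounded, it is analytic.
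\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ext}]
The contractive $B(\cE,\cF)$-valued free functions form a compact set in the topology of pointwise weak operator convergence. Each condition $F(X)\alpha=\beta$ is closed, and finitely many such conditions amount to a single one at the direct sum of the points. So a family of triples $(X,\alpha,\beta)$ that is closed under direct sums has a common contractive interpolant as soon as each triple satisfies \eqref{e:pick}.

For (a), let $G$ be the given function, scaled to have supremum norm one, and use the triples $(X,\alpha,G(X)\alpha)$ with $X\in\cV$. If $SXS^{-1}\in\Omega$, then $SXS^{-1}\in\cV$, and
\[
 \|SG(X)\alpha\|=\|G(SXS^{-1})S\alpha\|\le\|S\alpha\|.
\]
For (b), use the triples $(X,a(X)\xi,b(X)\xi)$ with $X\in\Omega$. If $X'=SXS^{-1}\in\Omega$, then
\[
 \|Sb(X)\xi\|=\|b(X')S\xi\|\le\|a(X')S\xi\|=\|Sa(X)\xi\|.
\]
The last assertion is (b) with $a$ the column $(a_i)$ and $b=\ve$.
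\end{proof}

\section{Pseudoconvex domains are analytic preimages of a ball}\label{sec:main}

In this section Theorem \ref{t:main} is obtained from Propositions \ref{p:sep} and \ref{p:env}. Let $\Omega$ be a pseudoconvex free domain. Let $\cS_0$ be the set of contractive free functions on $\Omega$ that take square matrix values, of any size, and vanish at $0$. For $X\in\tOm$ put
\[
 \nu(X)=\sup\{\|F(X)\|:F\in\cS_0\}.
\]
This number is finite, since $\nu\le1$ on $\Omega$ and
\begin{equation}\label{e:nu}
 \nu(SXS^{-1})\le\|S\|\,\|S^{-1}\|\,\nu(X).
\end{equation}
The members of $\cS_0$ of a given size form a separable space under locally uniform convergence on each level. Choose a countable dense set for each size, and let $\delta$ be the direct sum of all the chosen functions. Then $\delta$ is a contractive free function, hence analytic, and $\|\delta(X)\|=\nu(X)$ on $\tOm$.

\begin{prop}[Separation]\label{p:sep}
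Let $X\in\tOm(n)$.
\begin{enumerate}[\rm(a)]
\item If $\nu(X)\le1$, then $I$ lies in the closure of $\cC(X)$. Hence $X$ lies in the closure of $\Omega(n)$.
\item $X\in\Omega$ if and only if $\nu(X)<1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose $I$ is not in the closure of the convex cone $\cC(X)$. Then there is a selfadjoint $\Gamma$ with $\tr\Gamma>0$ and $\tr(P\Gamma)\le0$ for all $P\in\cC(X)$. Write $\Gamma=\sum_{i=1}^n(\beta_i\beta_i^*-\alpha_i\alpha_i^*)$ with $\alpha_i,\beta_i\in\C^n$. For every $S$,
\[
 \|S\beta\|^2-\|S\alpha\|^2=\tr(S^*S\,\Gamma).
\]
Thus \eqref{e:pick} holds, while $\|\beta\|>\|\alpha\|$. Theorem \ref{t:pick} gives an $n\times n$ contractive free function $G$ with $\|G(X)\|>1$. After scaling slightly, we may assume in addition that $\sup_\Omega\|G\|<1$.

Let $a=G(0)$. The function $I-a^*G$ is invertible on $\Omega$, and hence on $\tOm$. Put
\[
 R=(I-a^*G)^{-1}(I-a^*a)^{1/2},\qquad F=(I-aa^*)^{-1/2}(G-a)R.
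\]
The usual identity for M\"obius maps reads $I-F^*F=R^*(I-G^*G)R$. It shows that $F\in\cS_0$ and $\|F(X)\|>1$. So $\nu(X)>1$.

(b) Suppose $X\in\Omega$. For small $t>0$, the tuple
\[
 X_t=\begin{bmatrix}X&tX\\0&0\end{bmatrix}
 =\begin{bmatrix}I&-tI\\0&I\end{bmatrix}\begin{bmatrix}X&0\\0&0\end{bmatrix}\begin{bmatrix}I&tI\\0&I\end{bmatrix}
\]
lies in $\Omega$. For $F\in\cS_0$, the same similarity gives $\|F(X_t)\|=\sqrt{1+t^2}\,\|F(X)\|$. Hence $\nu(X)\le(1+t^2)^{-1/2}<1$.

Conversely, suppose $\nu(X)<1$. By \eqref{e:nu}, part (a) applies to $P^{1/2}XP^{-1/2}$ for all selfadjoint $P$ near $I$. It says that all such $P$ lie in the closure of $\cC(X)$. An open convex set is the interior of its closure, so $I\in\cC(X)$.
\end{proof}

\begin{prop}\label{p:env}
The similarity envelope $\tOm$ is pseudoconvex.
\end{prop}

\begin{proof}
We verify the continuity principle. Let discs $\psi_k$ in $\tOm(n)$ converge uniformly to $\psi$, with $\psi(\TT)\subseteq\tOm(n)$. The set of pairs $(z,P)$ with $z\in\TT$ and $P\in\cC(\psi(z))$ is open, and its fibers over $\TT$ are nonempty and convex. A partition of unity gives a continuous section $z\mapsto P(z)$. By uniform approximation we may take $P$ to be a trigonometric polynomial. By the matrix Fej\'er--Riesz theorem, $P=S^*S$ on $\TT$ for a matrix polynomial $S$ that is invertible on $\Dbar$.

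The disc $S\psi S^{-1}$ maps $\TT$ into $\Omega$. So does $S\psi_kS^{-1}$ for large $k$, and this disc takes all its values in $\tOm$. By the maximum principle, $\|\delta\|<1$ on all of it. By Proposition \ref{p:sep}(b), it takes its values in $\Omega$. The continuity principle for $\Omega(n)$ now shows that $S\psi S^{-1}$ takes its values in $\Omega$. Thus $\psi(\Dbar)\subseteq\tOm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Propositions \ref{p:sep}(b) and \ref{p:env} give one implication. For the other, $\|\delta\|$ is continuous and plurisubharmonic on $\tOm(n)$. A strict sublevel set of such a function in a pseudoconvex open set is pseudoconvex.
\end{proof}

Belinschi and Vinnikov \cite{BV} introduced an intrinsic metric of Kobayashi type on nc domains. For a pseudoconvex $\Omega$, points $X,Y\in\Omega$ and a tuple $E$ of maps $H_Y\to H_X$, it is
\[
 \|E\|_{X,Y}=\inf\Big\{\frac1t:\ t>0,\ \begin{bmatrix}X&tE\\0&Y\end{bmatrix}\in\Omega\Big\}.
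\]
The upper right block of the value of a free function $F$ at this tuple is $t\,\Delta F(X,Y)[E]$, where $\Delta F(X,Y)$ is linear \cite[Chapter 2]{KVV14}. Lempert's theorem \cite{Lem81} equates the Kobayashi and Carath\'eodory metrics of a convex domain. The next corollary is an analog that needs only pseudoconvexity.

\begin{cor}
For every free function $F$ with $\|F(Z)\|<1$ at each $Z\in\Omega$,
\[
 \big\|(I-F(X)F(X)^*)^{-1/2}\,\Delta F(X,Y)[E]\,(I-F(Y)^*F(Y))^{-1/2}\big\|\le\|E\|_{X,Y}.
\]
For $F=\delta$, equality holds for all $X$, $Y$ and $E$.
\end{cor}

\begin{proof}
If $\|a\|,\|c\|<1$, then $\left[\begin{smallmatrix}a&b\\0&c\end{smallmatrix}\right]$ has norm less than one exactly when $(I-aa^*)^{-1/2}b(I-c^*c)^{-1/2}$ does. This gives the inequality. Equality for $\delta$ follows from \eqref{e:main} and Corollary \ref{c:adm}(d).
\end{proof}

\section{Proper maps into a convex set}\label{sec:proper}

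The goal of this section is Theorem \ref{t:proper}. The function $\delta$ accounts for the part of the boundary of $\Omega$ that lies in $\tOm$. What is missing is a function that tends to infinity at the boundary of $\tOm$.

\subsection{Two approximation lemmas}
Both lemmas are used again in Section \ref{sec:oka}.

\begin{lemma}\label{l:almost}
Let $\rho$ be a gauge and let $\|X\|,\|Z\|\le R$. If $V$ is an isometry with $\|ZV-VX\|\le\eta$ and $\|V^*Z-XV^*\|\le\eta$, then $\rho(X)\le\rho(Z)+\omega_R(2\eta)$.
\end{lemma}

\begin{proof}
Let $Q=I-VV^*$ and $Z'=VXV^*+QZQ$. Then $\|Z'\|\le R$, and $\rho(X)\le\rho(Z')$ by (G1) and (G2). The difference $Z-Z'=(ZV-VX)V^*+V(V^*Z-XV^*)Q$ has norm at most $2\eta$.
\end{proof}

\begin{lemma}\label{l:moments}
Let $K$ be a nonempty set of tuples closed under direct sums. Let $\cO$ be a unital algebra of scalar-valued free functions that are defined at $X$ and bounded on $K$. Suppose $\|F(X)\|\le\sup_K\|F\|$ for all matrices $F$ over $\cO$. Given $f_1,\dots,f_r\in\cO$ and $\ve>0$, there are $Z\in K$ and an isometry $V:H_X\to H_Z$ such that $\|V^*f_i(Z)V-f_i(X)\|<\ve$ for all $i$.
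\end{lemma}

\begin{proof}
The tuples $(V^*f_i(Z)V)_i$, with $Z\in K$ and $V$ an isometry, form a matrix convex set. Suppose $(f_i(X))_i$ is not in its closure. The Effros--Winkler separation theorem \cite{EW97} then gives matrices $A_i$ such that $G=A_0+\sum_iA_if_i$ satisfies $\real G\preceq0$ on $K$, while $\real G(X)$ has an eigenvalue $c>0$. For $t>0$ we get $\sup_K\|I+tG\|^2\le1+t^2\sup_K\|G\|^2$ and $\|I+tG(X)\|^2\ge1+2ct$. For small $t$ this contradicts the hypothesis.
\end{proof}

\subsection{Hulls stay away from the boundary}
Let $\Omega=\{\rho<0\}$ be regular and pseudoconvex, with $\rho$ scaled so that $\rho(0)=-1$. The sets
\[
 K_m=\{X:\rho(X)\le-1/m,\ \|X\|\le m\},\qquad m\ge1,
\]
are closed under direct sums, and their interiors exhaust $\Omega$. By (G3) there are numbers $d_m>0$ such that
\begin{equation}\label{e:dm}
 Z\in K_m,\ \ \|E\|\le d_m\quad\Longrightarrow\quad Z+E\in\Omega .
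\end{equation}
Let $\cO$ be the algebra of scalar-valued free functions on $\Omega$ that are bounded on each $K_m$. Its elements are analytic, and it contains the coordinate functions. Define
\[
 \hK_m=\{X\in\tOm:\|F(X)\|\le\sup\nolimits_{K_m}\|F\|\text{ for all matrices $F$ over }\cO\}.
\]

\begin{prop}\label{p:hull}
If $X\in\hK_m$ and $\|E\|<d_m$, then $X+E\in\Omega$. Consequently each $\hK_m(n)$ is a compact subset of $\Omega(n)$.
\end{prop}

The proof uses the following lemma. Fix $Y,Y'\in\tOm$, a positive integer $n$, a tuple $E$ of maps $\C^n\to H_Y$ and a tuple $E'$ of maps $H_{Y'}\to\C^n$. For $Z\in\tOm$ and linear maps $V:\C^n\to H_Z$ and $U:H_Z\to\C^n$, let
\[
 B(Z,U,V)=\begin{bmatrix}Y&EU&0\\0&Z&VE'\\0&0&Y'\end{bmatrix}.
\]
This tuple lies in $\tOm$ by Corollary \ref{c:adm}(d). Either of $Y$ and $Y'$ may be absent.

\begin{lemma}\label{l:replace}
Let $G$ be a matrix-valued contractive free function on $\Omega$. Suppose $\|G(B(Z,V^*,V))\|\le1$ for all $Z\in K_m$ and all isometries $V$. Then $\|G(B(X,I,I))\|\le1$ for all $X\in\hK_m(n)$.
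\end{lemma}

\begin{proof}
By the difference-differential calculus \cite[Chapters 2 and 3]{KVV14}, $G(B(Z,U,V))$ is block upper triangular with diagonal blocks $G(Y)$, $G(Z)$ and $G(Y')$. Its $(1,2)$ block is linear in $U$ and independent of $V$. Its $(2,3)$ block is linear in $V$ and independent of $U$. Its $(1,3)$ block is bilinear in $(U,V)$. Therefore
\[
 \Phi(Z,U,V)=(I\oplus U\oplus I)\,G(B(Z,U,V))\,(I\oplus V\oplus I),
\]
a matrix whose size does not depend on $Z$, is a constant plus a bilinear function of $(U,V)$. So each of its scalar entries has the form
\begin{equation}\label{e:entry}
 c+\sum_{a,b=1}^n e_a^*\,Uf_{ab}(Z)V\,e_b,
\end{equation}
where $c$ is a constant, $(e_a)$ is the standard basis, and the operators $f_{ab}(Z)$ on $H_Z$ are uniquely determined.

We claim that $f_{ab}\in\cO$. If $T:Z\to Z'$ is an intertwiner, then $I\oplus T\oplus I$ is an intertwiner $B(Z,UT,V)\to B(Z',U,TV)$. Hence $\Phi(Z,UT,V)=\Phi(Z',U,TV)$ for all $U$ and $V$, which says that $Tf_{ab}(Z)=f_{ab}(Z')T$. Next fix $l$, and fix similarities carrying $Y$ and $Y'$ into $\Omega$. Their images lie in some $K_{l'}$ with $l'\ge l$. By \eqref{e:dm} there is an $\ve>0$ such that these similarities carry $B(Z,U,V)$ into $\Omega$ whenever $Z\in K_l$ and $\|U\|,\|V\|\le\ve$. Thus $\Phi$ is uniformly bounded for such $Z$, $U$ and $V$. Taking $U$ and $V$ of rank one in \eqref{e:entry} shows that $f_{ab}$ is bounded on $K_l$. The claim follows.

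Apply Lemma \ref{l:moments} to the finitely many functions $f_{ab}$ arising from the entries of $\Phi$. It shows that $G(B(X,I,I))=\Phi(X,I,I)$ is a limit of matrices $\Phi(Z,V^*,V)$ with $Z\in K_m$ and $V$ an isometry. These matrices are contractions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hull}]
Consider block bidiagonal tuples $B$ with diagonal blocks $Z^1,\dots,Z^N$ and with superdiagonal blocks of norm at most $d_m$. We show by induction on $i$ that $\nu(B)\le1$ whenever $Z^1,\dots,Z^i\in\hK_m$ and $Z^{i+1},\dots,Z^N\in K_m$. For $i=0$, \eqref{e:dm} gives $B\in\Omega$. For the step, write $B=B(Z^i,I,I)$, where $Y$ and $Y'$ are the parts of $B$ before and after the $i$-th block. If $Z\in K_m$ and $V$ is an isometry, then $B(Z,V^*,V)$ is covered by the case $i-1$. Lemma \ref{l:replace}, applied to each $G\in\cS_0$, completes the induction.

Now let $X\in\hK_m$ and $\|E\|\le d_m$, and take $B_N=I_N\otimes X+J_N\otimes E$. Since $\nu(B_N)\le1$, Proposition \ref{p:sep}(a) gives $\rho(B_N)\le0$. The isometry $V\xi=N^{-1/2}(\xi,\dots,\xi)$ satisfies
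\[
 \|B_NV-V(X+E)\|\le d_mN^{-1/2},\qquad\|V^*B_N-(X+E)V^*\|\le d_mN^{-1/2}.
\]
Letting $N\to\infty$ in Lemma \ref{l:almost} gives $\rho(X+E)\le0$. Hence, if $\|E\|<d_m$, then $X+E$ is an interior point of $\{\rho\le0\}$. By regularity, $X+E\in\Omega$.

It follows that the closure of $\hK_m(n)$ lies in $\Omega(n)$. The set $\hK_m(n)$ is relatively closed in $\tOm(n)$, and it is bounded because $\cO$ contains the coordinate functions. So it is compact.
\end{proof}

\subsection{Proof of Theorem~\ref{t:proper}}
If $q$ exists, then $\|F\|-\log(1-\|\delta\|)$ is a continuous plurisubharmonic exhaustion function on each level.

Conversely, suppose $\Omega$ is pseudoconvex, and let $\delta$ be as in Theorem \ref{t:main}. The sets
\[
 L_m=\{X\in\tOm:\|F(X)\|\le m\sup\nolimits_{K_m}\|F\|\text{ for all matrices $F$ over }\cO\}
\]
increase to $\tOm$. Paulsen's theorem \cite[Theorem 9.1]{Pau02} says that a unital homomorphism of an operator algebra with completely bounded norm at most $m$ is similar to a completely contractive one, via a similarity of condition number at most $m$. Apply it to evaluation at $X\in L_m$ on the algebra $\cO|_{K_m}$. We obtain $X=SX'S^{-1}$ with $X'\in\hK_m$ and $\|S\|\,\|S^{-1}\|\le m$. By Proposition \ref{p:hull}, $L_m(n)$ is contained in a compact subset of $\tOm(n)$.

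For each $n$, choose a locally finite cover of $\tOm(n)$ by nonempty compact sets, and discard the finitely many members that meet $L_n(n)$. For each remaining member $C$, let $m_C\ge n$ be the largest $m$ such that $C\cap L_m=\emptyset$. For a given $m$, only finitely many $C$, over all levels together, have $m_C\le m$. Indeed, such a $C$ lies at a level $n\le m$ and meets $L_{m+1}(n)$.

For each point of $C$ there is a matrix over $\cO$ whose norm is at most $1$ on $K_{m_C}$ and exceeds $m_C$ at that point. By compactness, a finite direct sum $F_C$ of such matrices has norm exceeding $m_C$ on all of $C$. Let $F=\bigoplus_CF_C$. On a given $K_m$, all but finitely many summands have norm at most $1$, and the others are bounded. Hence $F$ is a free function that is bounded on each $K_m$, and so it is analytic. The set $\{X\in\tOm(n):\|F(X)\|\le R\}$ is relatively closed and meets only finitely many members of the cover, so it is compact. By \eqref{e:main}, the map $q=(\delta,F)$ is proper. \qed

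\section{Polynomial hulls are plurisubharmonic hulls}\label{sec:oka}

This section proves Theorem \ref{t:oka}. The main step is to construct, for a point $X$ of the polynomial hull, a bounded analytic disc with two properties. Its center nearly has $X$ as a direct summand, and most of its boundary is close to $K$. For $0<\ve<1$, let
\[
 D_\ve=\{z\in\Dbar:|z+1|\ge\ve\}.
\]

\begin{prop}\label{p:discs}
Suppose $K$ is closed under direct sums, $\|Z\|\le R$ for all $Z\in K$, and $X$ satisfies Theorem \ref{t:oka}(i). Given $0<\ve<1$ and $\eta>0$, there exist $N$, a point $Z\in K(N)$, an isometry $V$, and a continuous map $\psi:D_\ve\to M_N(\C)^\gv$, analytic in the interior, such that
\begin{enumerate}[\rm(a)]
\item $\|\psi(z)\|\le5R$ for all $z\in D_\ve$;
\item for $z\in D_\ve\cap\TT$, the tuple $\psi(z)$ is within $\eta$ of a unitary conjugate of $Z$; and
\item $\|\psi(0)V-VX\|\le\eta$ and $\|V^*\psi(0)-XV^*\|\le\eta$.
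\end{enumerate}
\end{prop}

\begin{proof}
We first build the disc from a dilation of $X$, and then transfer it to matrices.

By Lemma \ref{l:moments}, there are $Z^k\in K$, acting on spaces $H_k$, and isometries $V_k$ such that $V_k^*p(Z^k)V_k\to p(X)$ for every nc polynomial $p$. Fix a free ultrafilter on $\mathbb N$. Let $\cH$ be the Hilbert space ultraproduct of the $H_k$, and let $\bZ$ and $\bV$ be the tuple and the isometry induced by $(Z^k)$ and $(V_k)$. Then $\bV^*p(\bZ)\bV=p(X)$ for all $p$. By Sarason's lemma \cite{Sar65}, the range of $\bV$ is semi-invariant. That is, there are mutually orthogonal projections $Q_1,Q_2,Q_3$ with sum $I$ such that $Q_2=\bV\bV^*$ and $Q_i\bZ Q_l=0$ for $i>l$.

The finite rank projections that dominate $Q_2$ and commute with the $Q_i$ form an approximate unit for the compact operators on $\cH$. The convex hull of an approximate unit contains a quasicentral one \cite[Theorem 1]{Arv77}. Hence there are finite rank operators $0\preceq h\preceq I$ that commute with the $Q_i$, satisfy $h\bV=\bV$, and make $\|h\bZ-\bZ h\|$ as small as desired.

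For $z\in D_\ve$ and $0\le t\le1$, let
\[
 \theta_z(t)=\frac{z+1-t}{1+(1-t)z}.
\]
This function is jointly continuous, analytic in $z$, and bounded by $1$. It is unimodular when $|z|=1$. Moreover $\theta_z(0)=1$ and $\theta_0(t)=1-t$. Define
\[
 \Psi(z)=\sum_{i\le l}\theta_z(h)^{\,l-i}\,Q_i\bZ Q_l,\qquad
 U_z=\sum_{i=1}^3\theta_z(h)^{\,3-i}\,Q_i .
\]
For $|z|=1$ the operator $U_z$ is unitary. The functions $\theta_z$ form a compact subset of $C[0,1]$. By polynomial approximation, $\|\theta_z(h)\bZ-\bZ\theta_z(h)\|$ is therefore small, uniformly in $z$, when $\|h\bZ-\bZ h\|$ is small. So we may fix $h$ such that $\|h\bZ-\bZ h\|\le\eta/2$ and
\begin{equation}\label{e:bdry}
 \|U_z\bZ U_z^*-\Psi(z)\|\le\eta/2\qquad\text{for } z\in D_\ve\cap\TT.
\end{equation}
Since $\theta_0(h)=I-h$ and $h\bV=\bV$,
\begin{equation}\label{e:center}
 \Psi(0)\bV-\bV X=Q_1(\bZ h-h\bZ)\bV,\qquad \bV^*\Psi(0)=X\bV^*.
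\end{equation}
Only the two block superdiagonals of $\bZ$ have been changed, and each has norm at most $R$. Hence $\|\Psi(z)-\bZ\|\le4R$.

Let $\cH_0=\rng h$. Let $\cH_1$ be the finite dimensional space spanned by $\cH_0$ and the spaces $Q_l\bZ_j\cH_0$ and $Q_l\bZ_j^*\cH_0$. Say that an operator is supported on a subspace if both its range and the range of its adjoint lie in that subspace. Because $\theta_z(0)=1$, the operator $u_z=U_z-I$ is supported on $\cH_0$. For the same reason, the tuples $\Psi(z)-\bZ$ and
\begin{equation}\label{e:expand}
 U_z\bZ U_z^*-\bZ=u_z\bZ+\bZ u_z^*+u_z\bZ u_z^*
\end{equation}
are supported on $\cH_1$.

Lift an orthonormal basis of $\cH_1$ to the spaces $H_k$ and apply the Gram--Schmidt process. For all $k$ in some member of the ultrafilter, this gives isometries $W_k:\cH_1\to H_k$ such that $(W_k\xi)_k$ represents $\xi$. Along the ultrafilter,
\begin{equation}\label{e:lift}
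 \|(Z^k_jW_k-W_k\bZ_j)|_{\cH_0}\|\to0,\qquad\|((Z^k_j)^*W_k-W_k\bZ_j^*)|_{\cH_0}\|\to0 .
\end{equation}
Put
\[
 \psi_k(z)=Z^k+W_k(\Psi(z)-\bZ)W_k^*,\qquad U_{k,z}=I+W_ku_zW_k^*.
\]
Then $\psi_k$ satisfies (a), and $U_{k,z}$ is unitary for $|z|=1$. By \eqref{e:expand} and \eqref{e:lift},
\[
 U_{k,z}Z^kU_{k,z}^*-\psi_k(z)=W_k\big(U_z\bZ U_z^*-\Psi(z)\big)W_k^*+o(1)
\]
in norm, uniformly in $z$. Since $\rng\bV\subseteq\cH_0$, the isometries $V_k'=W_k\bV$ satisfy
\begin{align*}
 \psi_k(0)V_k'-V_k'X&=W_k\big(\Psi(0)\bV-\bV X\big)+o(1),\\
 V_k'^*\psi_k(0)-XV_k'^*&=\big(\bV^*\Psi(0)-X\bV^*\big)W_k^*+o(1).
\end{align*}
By \eqref{e:bdry} and \eqref{e:center}, the choice $Z=Z^k$, $V=V_k'$ and $\psi=\psi_k$ satisfies (b) and (c) for a suitable $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:oka}]
The function $X\mapsto\|p(X)\|$ is a plurisubharmonic gauge, so (ii) implies (i).

Assume (i). Neither supremum changes if direct sums are adjoined to $K$, so we may assume Proposition \ref{p:discs} applies. Note that (i) gives $\|X\|\le R$. Let $\rho$ be a plurisubharmonic gauge, and put $s=\sup_K\rho$ and $\omega=\omega_{5R}$. By (G2), $\rho$ takes the same value at the origin of every level. By (G3), it therefore has a finite upper bound $c$ on $\{\|Y\|\le5R\}$.

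Let $\mu_\ve$ be the harmonic measure of $\partial D_\ve\setminus\TT$ in $D_\ve$, seen from $0$. It tends to $0$ with $\ve$. Take $\psi$ from Proposition \ref{p:discs}. The function $\rho\circ\psi$ is continuous on $D_\ve$ and subharmonic in the interior. It is at most $c$ everywhere, and at most $s+\omega(\eta)$ on $D_\ve\cap\TT$. By Lemma \ref{l:almost},
\[
 \rho(X)-\omega(2\eta)\le\rho(\psi(0))\le(1-\mu_\ve)\big(s+\omega(\eta)\big)+\mu_\ve c.
\]
Letting $\eta$ and $\ve$ tend to $0$ gives $\rho(X)\le s$.

For the last assertion of the theorem, take $K=\{\rho\le0\}$, which we may assume is nonempty. A point $X\notin K$ violates (ii) and hence (i). After scaling, some $p$ satisfies $\sup_K\|p\|\le1<\|p(X)\|$.
\end{proof}

\begin{thebibliography}{AHKM18}

\bibitem[Agl88]{Agl88} J. Agler, \emph{An abstract approach to model theory}, in: Surveys of some recent results in operator theory, Vol.~II, Pitman Res. Notes Math. Ser. 192, 1988, 1--23.

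\bibitem[AM03]{AM03} J. Agler, J.E. McCarthy, \emph{Norm preserving extensions of holomorphic functions from subvarieties of the bidisk}, Ann. of Math. 157 (2003), 289--312.

\bibitem[AM15a]{AM15a} J. Agler, J.E. McCarthy, \emph{Global holomorphic functions in several noncommuting variables}, Canad. J. Math. 67 (2015), 241--285.

\bibitem[AM15b]{AM15b} J. Agler, J.E. McCarthy, \emph{Pick interpolation for free holomorphic functions}, Amer. J. Math. 137 (2015), 1685--1701.

\bibitem[Arv77]{Arv77} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

\bibitem[AHKM18]{AHKM18} M. Augat, J.W. Helton, I. Klep, S. McCullough, \emph{Bianalytic maps between free spectrahedra}, Math. Ann. 371 (2018), 883--959.

\bibitem[Bal15]{Bal15} S. Balasubramanian, \emph{Toeplitz corona and the Douglas property for free functions}, J. Math. Anal. Appl. 428 (2015), 1--11.

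\bibitem[BMV18]{BMV18} J.A. Ball, G. Marx, V. Vinnikov, \emph{Interpolation and transfer-function realization for the noncommutative Schur--Agler class}, Oper. Theory Adv. Appl. 262 (2018), 23--116.

\bibitem[BV]{BV} S.T. Belinschi, V. Vinnikov, \emph{Noncommutative hyperbolic metrics}, arXiv:1707.09762.

\bibitem[CLW92]{CLW92} B. Cole, K. Lewis, J. Wermer, \emph{Pick conditions on a uniform algebra and von Neumann inequalities}, J. Funct. Anal. 107 (1992), 235--254.

\bibitem[DM82]{DM82} P. Deligne, J.S. Milne, \emph{Tannakian categories}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982, 101--228.

\bibitem[DHKMV]{DHKMV} H. Dym, J.W. Helton, I. Klep, S. McCullough, J. Vol\v{c}i\v{c}, \emph{Plurisubharmonic noncommutative rational functions}, J. Math. Anal. Appl. 492 (2020).

\bibitem[EW97]{EW97} E.G. Effros, S. Winkler, \emph{Matrix convexity: operator analogues of the bipolar and Hahn--Banach theorems}, J. Funct. Anal. 144 (1997), 117--152.

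\bibitem[Gre12]{Gre12} J.M. Greene, \emph{Noncommutative plurisubharmonic polynomials part II: local assumptions}, J. Math. Anal. Appl. 396 (2012), 481--496.

\bibitem[GHV11]{GHV11} J.M. Greene, J.W. Helton, V. Vinnikov, \emph{Noncommutative plurisubharmonic polynomials part I: global assumptions}, J. Funct. Anal. 261 (2011), 3390--3417.

\bibitem[HM12]{HM12} J.W. Helton, S. McCullough, \emph{Every convex free basic semi-algebraic set has an LMI representation}, Ann. of Math. 176 (2012), 979--1013.

\bibitem[KVV14]{KVV14} D.S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov, \emph{Foundations of free noncommutative function theory}, Math. Surveys Monogr. 199, Amer. Math. Soc., 2014.

\bibitem[Lem81]{Lem81} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981), 427--474.

\bibitem[McC96]{McC96} S. McCullough, \emph{Nevanlinna--Pick type interpolation in a dual algebra}, J. Funct. Anal. 135 (1996), 93--131.

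\bibitem[Pas]{Pas} J.E. Pascoe, \emph{Noncommutative free universal monodromy, pluriharmonic conjugates, and plurisubharmonicity}, arXiv:2002.07801.

\bibitem[Pau02]{Pau02} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge Univ. Press, 2002.

\bibitem[Pol93]{Pol93} E.A. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. 42 (1993), 85--144.

\bibitem[Ran86]{Ran86} R.M. Range, \emph{Holomorphic functions and integral representations in several complex variables}, Grad. Texts in Math. 108, Springer, 1986.

\bibitem[SSS18]{SSS18} G. Salomon, O.M. Shalit, E. Shamovich, \emph{Algebras of bounded noncommutative analytic functions on subvarieties of the noncommutative unit ball}, Trans. Amer. Math. Soc. 370 (2018), 8639--8690.

\bibitem[Sar65]{Sar65} D. Sarason, \emph{On spectral sets having connected complement}, Acta Sci. Math. (Szeged) 26 (1965), 289--299.

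\bibitem[Sib87]{Sib87} N. Sibony, \emph{Probl\`eme de la couronne pour des domaines pseudoconvexes \`a bord lisse}, Ann. of Math. 126 (1987), 675--682.

\bibitem[Voi91]{Voi91} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991), 267--271.

\end{thebibliography}

\end{document}
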